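\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lop}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Non-Lipschitz Scalar Minimizers of Analytic Convex Integrals with Standard Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scalar minimizers of $\int F(\nabla u)\,dx$ are H\"older continuous when $F$ is convex with quadratic growth. We show that in dimensions $n\ge4$ they need not be locally Lipschitz, even when $F$ is real analytic and has a positive definite Hessian everywhere. In fact, every smooth integrand with positive definite Hessian can be approximated, together with its gradient and within any positive continuous tolerance, by an analytic one for which the interior gradient estimate fails. In the superlinear case, the new integral has a continuous minimizer with infinite slope along a segment. With a continuous source term, unbounded gradients occur already in dimension three. The proof traps an exact solution between two explicit barriers and uses no quantitative ellipticity.
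\end{abstract}

\section{Introduction}

Steady flows in porous media, among many other models, lead to the equation
\begin{equation}\label{eq}
\nabla\cdot\big(DF(\nabla u)\big)=0
\end{equation}
for a scalar function $u$, where $F:\R^n\to\R$ is convex. It is the Euler--Lagrange equation of $\int F(\nabla u)\,dx$. Darcy's law corresponds to $F(z)=|z|^2/2$, and the Forchheimer laws to other radial functions with power growth. We call $F$ \emph{regular} if it is smooth and $D^2F(z)$ is positive definite for every $z$. By the theorem of De Giorgi and Nash \cite{DG,Nash}, a locally Lipschitz minimizer for a regular $F$ is smooth, and it is analytic if $F$ is. For regular integrands, Hilbert's nineteenth problem is therefore a question about gradient bounds.

Some growth restriction is needed. If $F$ grows with very different powers in different directions, minimizers can be unbounded \cite{Gia,Mar}; see \cite{HS} for the sharp range. Under the standard growth condition
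\begin{equation}\label{growth}
C^{-1}|z|^p-C\le F(z)\le C(1+|z|^p),\qquad p>1,
\end{equation}
they are H\"older continuous \cite{GG}. If $F$ is asymptotic to $|z|^2/2$, their gradients are locally integrable to every finite power \cite{DK,SS}. The known Lipschitz bounds require more: convergence of $D^2F$ at infinity \cite{CE}, uniform convexity at infinity \cite{FFM}, control of the eigenvalues of $D^2F$ \cite{Mar,BS,MM}, or a special structure \cite{BBLV}. In the other direction, there are non-Lipschitz minimizers for vector-valued problems \cite{SY,DKZ} and, very recently, for planar scalar problems in the linear growth setting \cite{DF}. Mooney \cite{Moo} found a scalar minimizer in $\R^4$ that is not $C^1$, but it is Lipschitz and its integrand is degenerate. As far as we know, the following basic question has remained open: are scalar minimizers locally Lipschitz when $F$ is convex, or even regular, and satisfies \eqref{growth}?

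We answer it negatively for all $n\ge4$ and $p>1$. Given \emph{any} regular $F_*$ and \emph{any} positive continuous function $\eta$, we construct a regular analytic $F$ with
\begin{equation}\label{close}
|F(z)-F_*(z)|+|DF(z)-DF_*(z)|<\eta(z)\quad\text{for all }z,
\end{equation}
for which \eqref{eq} has no interior gradient estimate. If $F_*$ is superlinear, there is a continuous minimizer that is not locally Lipschitz. In particular, $F$ may approach the Dirichlet integrand at infinity, in value and in gradient, as fast as one wishes.

Hoang and Kieu \cite{HK} bound the gradient of Forchheimer flows on the whole domain without first proving a H\"older estimate. Their boundary step \cite[Proposition 5.1]{HK}, which adapts a technique of Ladyzhenskaya and Ural'tseva, corrects an approximate subsolution by a term that is convex in the single variable $x_n$. One diagonal coefficient of the operator then absorbs all errors, because its dependence on the gradient cancels. The slope is read off where the barrier touches. Our barriers have a similar form, but give an infinite slope instead of a finite one. First, we build an approximate solution $v$ in $n-1$ variables with $\partial_1v\to\infty$ at the origin. Second, we give $F$ a large second derivative in $z_n$, and add to $v$ a corrector in $x_n$ whose amplitude is inversely proportional to that derivative. This produces a subsolution and a supersolution that touch along the $x_n$-axis. Finally, we solve the Dirichlet problem between them. As in Pogorelov's example for the Monge--Amp\`ere equation \cite{Pog}, the singularities reach the boundary.

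Section \ref{prelim} fixes the notation and contains three elementary lemmas. Section \ref{previous} states the two classical theorems that we use. The approximate solution is constructed in section \ref{approx}, where Proposition \ref{cross} is the main step. The integrand and the barriers are obtained in section \ref{barriers}. The main results, Theorems \ref{main} and \ref{source}, are proved in section \ref{results}.

\section{Preliminaries}\label{prelim}

Let $n\ge4$ and $d=n-2\ge2$. We write $x=(x_1,x',x_n)\in\R\times\R^d\times\R$ and $\bar x=(x_1,x')$, and likewise for the gradient variable $z$. The operators $\nabla'$ and $\Delta'$ act on $x'$. A function of $\bar x$ is also regarded as a function of $x$. Balls $B_r$ are centered at the origin of the space in use. In any dimension, we set
\[
\Lop_Fu=\nabla\cdot\big(DF(\nabla u)\big)=\operatorname{tr}\big(D^2F(\nabla u)\nabla^2u\big).
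\]
We fix $\chi\in C_c^\infty(B_1)$ on $\R^d$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$.

Convex functions will be glued by the usual smoothed maximum, see e.g. \cite{Aza}. Fix a smooth convex function $\Theta$ with $\Theta(s)=0$ for $s\le-1$ and $\Theta(s)=s$ for $s\ge1$. For $\tau>0$, let
\[
M_\tau(P,Q)=P+\tau\,\Theta\Big(\frac{Q-P}\tau\Big).
\]
This function is nondecreasing in both arguments, and
\begin{equation}\label{M}
\begin{gathered}
\max\{P,Q\}\le M_\tau(P,Q)\le\max\{P,Q+\tau\},\\
M_\tau(P,Q)=\max\{P,Q\}\quad\text{if }|P-Q|\ge\tau.
\end{gathered}
\end{equation}
If $P$ and $Q$ are regular functions, so is $M_\tau(P,Q)$, since its Hessian is at least $(1-\Theta')D^2P+\Theta'D^2Q$.

The first lemma changes the slope in $x_1$ at a small cost in the other derivatives.

\begin{lemma}\label{thin}
Let $\gamma,\theta>0$ and let $V$ be a neighborhood of $0$ in $\R^{1+d}$. There is $w\in C_c^\infty(V)$ such that $w=\gamma x_1$ near $0$ and
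\[
-\theta\le\partial_1w\le\gamma,\qquad|\nabla'w|+|\Delta'w|\le\theta.
\]
\end{lemma}

\begin{proof}
Take $\phi\in C_c^\infty(\R)$ with $\phi(s)=\gamma s$ near $0$ and $-\theta\le\phi'\le\gamma$. Put $w=\sigma\phi(x_1/\sigma)\chi(x'/\rho)$, choosing first $\rho$ and then $\sigma$ small.
\end{proof}

The second lemma is a form of the classical example of a function with bounded Laplacian and large Hessian. Let $S$ be the $d\times d$ matrix $\operatorname{diag}(1,\dots,1,1-d)$. Then $\operatorname{tr}S=0$ and, because $d\ge2$, we have $|S\xi|\ge|\xi|$.

\begin{lemma}\label{saddle}
Let $\lambda\ge2$ and $r=e^{-3\lambda^2}$. There is $U\in C_c^\infty(\R^d\setminus\{0\})$, supported in $\{|x'|\le e^{-\lambda^2}\}$, such that
\[
|\Delta'U|\le C/\lambda,\qquad|U|+|x'||\nabla'U|\le C\lambda|x'|^2,
\]
and $\nabla'U=\lambda Sx'$ for $r/\lambda\le|x'|\le\lambda r$. The constant $C$ depends only on $d$.
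\end{lemma}

\begin{proof}
Fix $\omega\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and let
\[
U=\frac\lambda2\,(Sx'\cdot x')\;\omega\big(\lambda^{-2}\log(|x'|/r)\big).
\]
The quadratic factor is harmonic. The derivatives of order $j=1,2$ of the last factor are bounded by $C\lambda^{-2}|x'|^{-j}$. All assertions follow.
\end{proof}

The third lemma provides a chain of affine functions that cut small overlapping caps off the graph of $F_*$ along the $z_1$-axis.

\begin{lemma}\label{caps}
Let $F_*$ be regular and let $\eta_0>0$ be continuous on $\R^n$. There are numbers $1<t_1<t_2<\cdots$ with $t_k\to\infty$, affine functions $\ell_k$, and numbers $\Lambda_k,\rho_k\in(0,1)$ with the properties below, where
\[
\ell_k^\pm=\ell_k\pm3\Lambda_k(1+|z|),\qquad I_k=[t_k,t_{k+1}]e_1,\qquad T_k=\{z:\dist(z,I_k)<\rho_k\}.
\]

{\rm(i)} We have $\ell_k^+\le F_*+\eta_0$ on $\R^n$, and $\ell_k^+\le F_*$ where $|z-t_ke_1|\ge1$.

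{\rm(ii)} There are $\delta_k>0$, $\kappa_k\in(t_k,t_{k+1})$ and $c_k\in\R^d$ such that
\[
(\ell_{k+1}-\ell_k)(\bar z,0)=\delta_k(z_1-\kappa_k+c_k\cdot z').
\]

{\rm(iii)} With $R_k=\max\{F_*,\sup_{j\ne k,k+1}\ell_j^+\}$, we have
\[
\max\{\ell_k^-,\ell_{k+1}^-\}\ge R_k+\Lambda_k+\Lambda_{k+1}\quad\text{on }T_k.
\]
\end{lemma}

\begin{proof}
Let $\pi_t$ be the affine function tangent to $F_*$ at $te_1$. By strict convexity, for each $R>1$ there is $\theta_R>0$ such that, for $t\in[1,R]$, the function $\pi_t+\theta_R(1+|z|)$ is at most $F_*+\eta_0$ everywhere and at most $F_*$ where $|z-te_1|\ge1$.

Given a partition $1=t_0<t_1<\cdots$ of $[1,\infty)$, let $\ell_k$ agree with $F_*$ at $t_{k-1}e_1$ and $t_{k+1}e_1$, and have the same derivatives in $z_2,\dots,z_n$ as $\pi_{t_k}$. If $t_{k+1}\le R$, then
\[
|\ell_k-\pi_{t_k}|\le C_R(t_{k+1}-t_{k-1})(1+|z|).
\]
We choose the partition so fine on each unit interval that (i) holds for all sufficiently small $\Lambda_k$.

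On the $z_1$-axis, $\ell_k>F_*$ exactly when $t_{k-1}<z_1<t_{k+1}$. Thus $\ell_{k+1}-\ell_k$ is negative at $t_ke_1$ and positive at $t_{k+1}e_1$, which gives (ii). Moreover, on $I_k$ we have $\ell_j\le F_*$ for $j\ne k,k+1$, and $\max\{\ell_k,\ell_{k+1}\}\ge F_*+5\gamma_k$ for some $\gamma_k>0$. We require
\[
3\Lambda_j(1+t_{k+1})\le\gamma_k\quad\text{whenever }\dist(t_je_1,I_k)\le1.
\]
These are finitely many conditions on each $\Lambda_j$. On $I_k$, the left-hand side in (iii) is then at least $F_*+4\gamma_k$, and the right-hand side is at most $F_*+3\gamma_k$. By (i), $R_k$ is locally a finite maximum, hence continuous. So (iii) holds for small $\rho_k$.
\end{proof}

\section{Previous results}\label{previous}

For smooth boundary data on a ball, the gradient is bounded globally by boundary barriers and the maximum principle. No growth condition on $F$ is needed.

\begin{theorem}[cf. \cite{GT}, Theorem 11.5]\label{dirichlet}
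Let $F$ be regular, $\Omega$ a ball, and $g\in C^\infty(\bar\Omega)$. There is $u\in C^2(\bar\Omega)$ with $\Lop_Fu=0$ in $\Omega$ and $u=g$ on $\partial\Omega$.
\end{theorem}

By convexity, this solution minimizes $\int_\Omega F(\nabla w)\,dx$ over $g+W_0^{1,1}(\Omega)$. The difference of two such solutions solves a linear uniformly elliptic equation, so it obeys the maximum principle.

\begin{theorem}[cf. \cite{Whi}, Lemma 6]\label{whitney}
Let $\tilde F\in C^2(\R^n)$ and let $\nu>0$ be continuous on $\R^n$. There is a real analytic function $F$ such that $|D^j(F-\tilde F)|<\nu$ on $\R^n$ for $j=0,1,2$.
\end{theorem}

\section{Approximate solutions}\label{approx}

Consider the integrand $|z'|^2/2+\delta\max\{z_1,0\}$. On either side of its crease, Lemma \ref{thin} changes $\partial_1v$ with almost no error in the equation. Crossing the crease is harder, because the flux must change by $\delta$ over a short distance. We shift the crease slightly for $z'$ near $0$, so that the crossing takes place only in a thin fibre around the $x_1$-axis. The flux needed in that fibre can be supplied from the side.

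\begin{proposition}\label{cross}
Let $t<\kappa<t'$, $\delta>0$, $c\in\R^d$ and $\eps\in(0,1)$. There are $\tau\in(0,\eps)$, $b\in C^\infty(\R^d)$ and $v\in C^\infty(\R^{1+d})$ such that:

{\rm(i)} $b$ vanishes near $0$, is constant outside $B_\eps$, and $|b|+|D^2b|\le\eps$;

{\rm(ii)} $v-tx_1\in C_c^\infty(B_\eps)$, $v=t'x_1$ near $0$, and $\dist(\nabla v,[t,t']e_1)<\eps$ everywhere;

{\rm(iii)} $|\Lop_Gv|\le\eps$ everywhere, where
\begin{equation}\label{G}
G(\bar z)=\frac{|z'|^2}2+\tau\,\Theta\Big(\frac{\delta(z_1-\kappa+c\cdot z')-b(z')}\tau\Big).
\end{equation}
\end{proposition}

\begin{proof}
Subtracting $\kappa x_1$ from $v$, we may assume $\kappa=0$, so that $t<0<t'$. We may also assume $c=0$. Indeed, suppose $v^0$ and $G^0$ serve for $c=0$ and $\eps/(1+|c|)$. Then $v(\bar x)=v^0(x_1,x'-cx_1)$ and $G(\bar z)=G^0(z_1+c\cdot z',z')$ serve for $c$ and $\eps$, because $\Lop_Gv(\bar x)=(\Lop_{G^0}v^0)(x_1,x'-cx_1)$.

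\textbf{Step 1.} We fix some auxiliary functions. Let $w$ be given by Lemma \ref{thin} with $\gamma=|t|$, $\theta=\eps/4$ and $V=B_{\eps/4}$. Choose $L\in(0,\eps/4)$ such that $w=|t|x_1$ for $|x_1|,|x'|\le L$. Choose also
\begin{itemize}
\item $\zeta\in C_c^\infty((-\eps/2,\eps/2))$ with $\zeta=1$ on $[-\eps/4,\eps/4]$;
\item $\Gamma\in C_c^\infty((-L,L))$ with $\Gamma(x_1)=4x_1$ near $0$ and $\Gamma'\le4$;
\item $\beta\in C^\infty(\R^d)$ with $0\le\beta\le4$, $\beta=0$ near $0$, and $\beta=4$ outside $B_1$.
\end{itemize}
For $\xi\in\R^d$, define
\[
N_0(x_1,\xi)=-2+\Gamma'(x_1)-\beta(S\xi),\qquad
m=\delta\,\partial_1\big[\Theta'(N_0)\big]=\delta\,\Theta''(N_0)\,\Gamma''(x_1).
\]
For $|\xi|\ge1$ we have $N_0\le-2$, hence $m=0$. Also, $m=0$ when $x_1\notin\operatorname{supp}\Gamma''$.

Let $\Phi_0(x_1,\cdot)$ be the Newtonian potential with $\Delta_\xi\Phi_0=-m$. It is smooth in $(x_1,\xi)$, and $|\Phi_0|+|\xi||\nabla_\xi\Phi_0|\le C\log|\xi|$ for $|\xi|\ge2$. Put $\Phi=\chi(\xi/A)\Phi_0$. For a large $A$, now fixed, we obtain
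\begin{equation}\label{Phi}
|\Delta_\xi\Phi+m|\le CA^{-2}\log A\le\eps/4.
\end{equation}
The function $\Phi$ belongs to $C_c^\infty((-L,L)\times B_A)$ and vanishes for $x_1$ near $0$.

\textbf{Step 2.} The only remaining parameter is a large number $\lambda>A$. The symbols $O(\cdot)$ refer to $\lambda\to\infty$ and are uniform in $\bar x$. With $r$ and $U$ from Lemma \ref{saddle}, set
\[
\tau=\lambda^{1/2}r^2,\qquad b(z')=\tau\beta\Big(\frac{z'}{\lambda r}\Big),\qquad\xi=\frac{x'}r,
\]
\begin{equation}\label{vtilde}
\tilde v=tx_1+\Big(1-\frac{2\tau}{\delta|t|}\Big)w+\zeta(x_1)U(x')
+\frac\tau\delta\,\Gamma(x_1)\chi(\xi/\lambda)+r^2\Phi(x_1,\xi).
\end{equation}
Since $\tau\to0$, $\lambda r\to0$ and $|D^2b|=O(\lambda^{-3/2})$, property (i) holds for large $\lambda$. The gradients of the last three terms in \eqref{vtilde} tend to zero uniformly. Hence, for large $\lambda$, we have $\tilde v-tx_1\in C_c^\infty(B_\eps)$ and $\dist(\nabla\tilde v,[t,0]e_1)<\eps$. Furthermore,
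\begin{equation}\label{lap}
\Delta'\tilde v=\Big(1-\frac{2\tau}{\delta|t|}\Big)\Delta'w+\Delta_\xi\Phi+O(\lambda^{-1}).
\end{equation}
Write $Y=\nabla'\tilde v/(\lambda r)$ and $N=\delta\tau^{-1}\partial_1\tilde v-\beta(Y)$. Differentiating \eqref{G} and using $\tau/(\lambda r^2)=\lambda^{-1/2}$, we find
\begin{equation}\label{LG}
\Lop_G\tilde v=\Delta'\tilde v+\delta\,\partial_1\big[\Theta'(N)\big]
-\lambda^{-1/2}\,\nabla_\xi\cdot\big[\Theta'(N)\,D\beta(Y)\big].
\end{equation}

\textbf{Step 3.} We show that the last two terms in \eqref{LG} add up to $m+O(\lambda^{-1/2})$. Let $Z=\{|x_1|\le L,\ |\xi|\le\lambda\}$.

Outside $Z$, the last two terms in \eqref{vtilde} vanish. Where $\zeta'=0$, the bound $\partial_1w\le|t|$ gives $\partial_1\tilde v\le-2\tau/\delta$. Where $\zeta'\ne0$, we have $\partial_1\tilde v=t+\zeta'U\le-2\tau/\delta$ for large $\lambda$. So $N\le-2$ outside $Z$, and the two terms vanish there, as does $m$.

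In $Z$, we have $w=|t|x_1$ and $\zeta=1$. Thus $Y=\nabla'U/(\lambda r)+E$, where
\[
E=\lambda^{-1}\nabla_\xi\Phi+\delta^{-1}\lambda^{-3/2}\,\Gamma(x_1)(D\chi)(\xi/\lambda).
\]
As a function of $(x_1,\xi)$, the field $E$ is $O(\lambda^{-1})$ in $C^1$. For $|\xi|\ge1/\lambda$, Lemma \ref{saddle} gives $Y=S\xi+E$. For $|\xi|\le1/\lambda$, both $Y$ and $S\xi+E$ are $O(\lambda^{-1})$, so they lie in the neighborhood of $0$ where $\beta=0$. We may therefore replace $Y$ by $S\xi+E$ in $\beta(Y)$ and $D\beta(Y)$ throughout $Z$. In particular,
\[
N=-2+\Gamma'(x_1)\chi(\xi/\lambda)+\delta\lambda^{-1/2}\partial_1\Phi-\beta(S\xi+E)\quad\text{in }Z.
\]
For $2\le|\xi|\le\lambda$, this gives $N\le-2+O(\lambda^{-1/2})<-1$. Again the two terms and $m$ vanish. For $|\xi|\le2$, it gives $N=N_0+O(\lambda^{-1/2})$ in $C^1$ with respect to $(x_1,\xi)$. There the first term is $m+O(\lambda^{-1/2})$ and the second is $O(\lambda^{-1/2})$, as claimed.

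Combining this with \eqref{Phi} and \eqref{lap} yields $|\Lop_G\tilde v|\le\eps/2+O(\lambda^{-1/2})$. We fix $\lambda$ so large that this is at most $\eps$, and that $\tau<\min\{\eps,\delta t'/2\}$.

\textbf{Step 4.} By \eqref{vtilde}, $\tilde v=(2\tau/\delta)x_1$ in a neighborhood $V\subset B_\eps$ of the origin. Take $\hat w\in C_c^\infty(V)$ from Lemma \ref{thin} with $\gamma=t'-2\tau/\delta$, and with $\theta<\min\{\eps,\tau/\delta\}$ so small that $b=0$ on $B_{2\theta}$. Let $v=\tilde v+\hat w$. In $V$ we have $\tau/\delta<\partial_1v\le t'$ and $|\nabla'v|\le\theta$. Hence $DG(\nabla v)=(\delta,\nabla'\hat w)$ and $|\Lop_Gv|=|\Delta'\hat w|\le\eps$ there. This proves (ii) and (iii).
\end{proof}

We now apply the proposition infinitely many times. Fix $F_*$, $\eta_0$ and the objects of Lemma \ref{caps}. For each $k$, choose a regular radial function $q_k^0$ on $\R^d$ with $q_k^0=|z'|^2/2$ near $0$ and $0\le q_k^0\le\Lambda_k|z'|$.

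Start with $q_1=q_1^0$, $v_0=t_1x_1$, $\tau_0=\Lambda_1$ and $\eps_0=1$. Suppose that $q_k$ is regular and equals $|z'|^2/2$ near $0$, and that $v_{k-1}=t_kx_1$ near $0$. Choose $\eps_k\in(0,\eps_{k-1}/2)$ such that
\begin{gather}
v_{k-1}=t_kx_1\ \text{ on }B_{2\eps_k},\qquad q_k=q_{k+1}^0=|z'|^2/2\ \text{ on }B_{2\eps_k},\label{e1}\\
2\eps_k\le\min\{\rho_k,\Lambda_k,\Lambda_{k+1}\},\label{e2}\\
\eps_k\max_{|z|\le t_{k+1}+1}\big(1+|z|+|F_*(z)|+|DF_*(z)|\big)\le2^{-k}.\label{e3}
\end{gather}
Proposition \ref{cross}, with the data $t_k<\kappa_k<t_{k+1}$, $\delta_k$, $c_k$ and $\eps_k$, provides $\tau_k$, $b_k$ and $v_k$. Put $q_{k+1}=q_{k+1}^0-b_k$. By \eqref{e1} and part (i) of the proposition, $q_{k+1}$ is regular and equals $|z'|^2/2$ near $0$. So the induction continues.

Let $A_1=\{\eps_2\le|\bar x|\le1\}$ and $A_k=\{\eps_{k+1}\le|\bar x|\le\eps_k\}$ for $k\ge2$. From now on, $v$ denotes the function with $v=v_k$ on $A_k$ and $v(0)=0$. For $(z,s)\in\R^n\times\R$, define
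\begin{equation}\label{Gk}
G_k(z,s)=M_{\tau_k}\big(\ell_k(z)+q_k(z')+\Lambda_ks,\ \ell_{k+1}(z)+q_{k+1}(z')+\Lambda_{k+1}s\big).
\end{equation}

\begin{corollary}\label{vcor}
The function $v$ is continuous for $|\bar x|\le1$ and smooth for $\bar x\ne0$. It satisfies
\begin{equation}\label{slope}
\lim_{s\to0}v(se_1)/s=+\infty.
\end{equation}
For $\bar x\in A_k$, we have
\begin{equation}\label{error}
\nabla v\in T_k,\qquad|\Lop_{G_k(\cdot,0)}v|\le\eps_k,\qquad\partial_sG_k(\nabla v,0)\ge2\eps_k.
\end{equation}
\end{corollary}

\begin{proof}
Near the sphere $|\bar x|=\eps_k$, both $v_{k-1}$ and $v_k$ equal $t_kx_1$, so $v$ is smooth off the origin. We have $v_k(0)=0$, $|\nabla v_k|\le t_{k+1}+1$ and $\partial_1v_k\ge t_k-1$. By \eqref{e3}, it follows that $|v|\le2^{-k}$ on $A_k$ for $k\ge2$. Also, $v(se_1)/s\ge t_k-1$ when $se_1\in A_k$. This proves the continuity and \eqref{slope}.

For $z_n=0$ and $|z'|<2\eps_k$, Lemma \ref{caps}(ii) and \eqref{e1} show that $G_k(z,0)$ is the sum of the affine function $\ell_k$ and the integrand \eqref{G} of the $k$-th step. The first two assertions in \eqref{error} thus follow from Proposition \ref{cross} and \eqref{e2}. The last one holds because $\partial_sG_k$ is a convex combination of $\Lambda_k$ and $\Lambda_{k+1}$.
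\end{proof}

\section{The integrand and the barriers}\label{barriers}

In \eqref{Gk}, we substitute for $s$ a smoothing of $|z_n|$ whose width decreases as $z_1$ grows. Let $h\in C^\infty(\R)$ satisfy
\begin{equation}\label{h}
0<h(t)\le1+|t|,\qquad h''(t)>0.
\end{equation}
Define
\[
\varrho(z)=\sqrt{z_n^2+h(z_1)^2},\qquad P_k(z)=\ell_k(z)+q_k(z')+\Lambda_k\varrho(z),
\]
\[
F_0=F_*,\qquad F_k=M_{\tau_{k-1}}(F_{k-1},P_k)\quad\text{for }k\ge1.
\]

\begin{lemma}\label{integrand}
The sequence $F_k$ is eventually constant on each bounded set. Its limit $\tilde F$ is regular, satisfies $F_*\le\tilde F\le F_*+\eta_0$, and
\begin{equation}\label{local}
\tilde F(z)=G_k(z,\varrho(z))\quad\text{on }T_k.
\end{equation}
\end{lemma}

\begin{proof}
The Hessian of $\varrho$ is at least $(hh''/\varrho)\,e_1\otimes e_1$, and $\partial_n^2\varrho=h^2/\varrho^3>0$. So it is positive definite in the variables $(z_1,z_n)$. Hence all $P_k$ and $F_k$ are regular. By \eqref{e2} and \eqref{h}, we have $\tau_{k-1}\le\Lambda_k$ and
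\[
|P_k-\ell_k|+\tau_{k-1}\le\Lambda_k\big(3+|z_1|+|z'|+|z_n|\big)\le3\Lambda_k(1+|z|).
\]
Thus $\ell_k^-\le P_k$ and $P_k+\tau_{k-1}\le\ell_k^+$. From \eqref{M} we get
\begin{equation}\label{mono}
F_{k-1}\le F_k\le\max\{F_{k-1},\ell_k^+\}.
\end{equation}
Together with Lemma \ref{caps}(i), this proves everything except \eqref{local}.

On $T_k$, inequality \eqref{mono} and Lemma \ref{caps}(iii) give
\[
F_{k-1}\le R_k,\qquad\max\{P_k,P_{k+1}\}\ge R_k+\tau_{k-1}+\tau_k.
\]
At a point where $P_k\ge R_k+\tau_{k-1}$, we have $F_k=P_k$. At any other point of $T_k$, the monotonicity of $M_\tau$ gives
\[
P_k\le F_k\le R_k+\tau_{k-1}\le P_{k+1}-\tau_k.
\]
In both cases $F_{k+1}=M_{\tau_k}(P_k,P_{k+1})\ge R_k$. By \eqref{mono}, the later steps do not change this value.
\end{proof}

The error in \eqref{error} is now absorbed by the coefficient $\partial_n^2\tilde F$, a step that resembles \cite[Proposition 5.1]{HK}. Near $z_n=0$ this coefficient contains the factor $1/h(z_1)$, so we give the corrector the amplitude $h(\partial_1v)$.

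\begin{proposition}\label{barrier}
One can choose $h$ satisfying \eqref{h} such that the functions
\[
u^\pm=v\pm h(\partial_1v)\sqrt{1-x_n^2}
\]
have the following properties on each set $K_k=A_k\times[-1/2,1/2]$:
\begin{gather}
\nabla u^\pm\in T_k,\qquad|u^\pm-v|\le|\bar x|,\label{b1}\\
\Lop_{\tilde F}u^->0>\Lop_{\tilde F}u^+,\qquad|\Lop_{\tilde F}v|<2\eps_k.\label{b2}
\end{gather}
\end{proposition}

\begin{proof}
We take $h=a^2$ on $[0,\infty)$ with a positive function $a$. Note that $v$, $G_k$ and $T_k$ do not depend on $a$.

(a) Fix $k$ and let $J_k=[t_k-1,t_{k+1}+1]$. We show that \eqref{b1} and \eqref{b2} hold on $K_k$ when $\mu=\|a\|_{C^2(J_k)}$ is below some $\mu_k>0$. All limits are taken as $\mu\to0$.

Put $g=\partial_1v$. Since $a(g)^2\to0$ in $C^2(K_k)$, we have $u^\pm\to v$ in $C^2(K_k)$. This gives \eqref{b1} for small $\mu$. Next,
\[
\partial_1u^\pm=g+a(g)\vartheta,\qquad\text{where }\vartheta=\pm2a'(g)\,\partial_1g\,\sqrt{1-x_n^2}\to0\text{ in }C^1(K_k).
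\]
Consequently,
\[
\frac{a(\partial_1u^\pm)}{a(g)}=1+\vartheta\int_0^1a'\big(g+\sigma a(g)\vartheta\big)\,d\sigma\to1\quad\text{in }C^1(K_k),
\]
and therefore
\[
W:=\frac{\partial_nu^\pm}{h(\partial_1u^\pm)}
=\mp\frac{x_n}{\sqrt{1-x_n^2}}\,\frac{a(g)^2}{a(\partial_1u^\pm)^2}
\to\mp\frac{x_n}{\sqrt{1-x_n^2}}\quad\text{in }C^1(K_k).
\]
It follows that, in $C^1(K_k)$,
\[
\varrho(\nabla u^\pm)=h(\partial_1u^\pm)\sqrt{1+W^2}\to0,\qquad
D\varrho(\nabla u^\pm)=\frac{h'(\partial_1u^\pm)e_1+We_n}{\sqrt{1+W^2}}\to\mp x_ne_n.
\]
By \eqref{local} and the chain rule,
\[
D\tilde F(\nabla u^\pm)\to D_zG_k(\nabla v,0)\mp x_n\,\partial_sG_k(\nabla v,0)\,e_n\quad\text{in }C^1(K_k).
\]
Since $v$ is independent of $x_n$, taking the divergence gives
\[
\Lop_{\tilde F}u^\pm\to\Lop_{G_k(\cdot,0)}v\mp\partial_sG_k(\nabla v,0)\quad\text{uniformly on }K_k.
\]
By \eqref{error}, this limit is at least $\eps_k$ for $u^-$ and at most $-\eps_k$ for $u^+$. Similarly, $\varrho(\nabla v)=h(g)$ and $D\varrho(\nabla v)=h'(g)e_1$ tend to zero in $C^1(K_k)$. Hence $\Lop_{\tilde F}v\to\Lop_{G_k(\cdot,0)}v$ uniformly. This proves \eqref{b2} for small $\mu$.

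(b) Each bounded interval meets finitely many $J_k$. We can therefore choose a smooth $\alpha>0$, small enough and decaying fast enough at $+\infty$, such that
\[
a(t)=\int_t^\infty(\sigma-t)\alpha(\sigma)\,d\sigma
\]
satisfies $\|a\|_{C^2(J_k)}<\mu_k$ for all $k$, and $a,|a'|\le1/2$ on $[0,\infty)$. On this half-line, $h=a^2$ has $0<h\le1/4$, $-1/2\le h'<0$ and $h''>0$. Extend $h$ smoothly to $\R$ with $h''>0$ and $-1\le h'<0$. Then \eqref{h} holds.
\end{proof}

\section{Solutions with unbounded gradient}\label{results}

\begin{theorem}\label{main}
Let $n\ge4$ and $\Omega=B_{1/2}\subset\R^n$. Let $F_*$ be regular and let $\eta>0$ be continuous on $\R^n$. There are a regular, real analytic integrand $F$ satisfying \eqref{close} and a function $u\in C(\bar\Omega)$ with the following properties.

{\rm(i)} For every $y\in(-1/2,1/2)$,
\[
\lim_{s\to0}\frac{u(se_1+ye_n)-u(ye_n)}s=+\infty.
\]

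{\rm(ii)} The function $u$ is the uniform limit of solutions $u_j\in C^2(\bar\Omega)$ of \eqref{eq}. In particular, the $u_j$ are uniformly bounded, while $\sup_{B_r}|\nabla u_j|\to\infty$ for every $r\in(0,1/2)$.

{\rm(iii)} If $F_*(z)/|z|\to\infty$ as $|z|\to\infty$, then $u\in W^{1,1}(\Omega)$ has finite energy and is the unique minimizer of $\int_\Omega F(\nabla w)\,dx$ over $w\in u+W_0^{1,1}(\Omega)$.
\end{theorem}

\begin{proof}
We may assume $\eta\le1$.

\textbf{Step 1.} We choose $F$. Suppose $\tilde F$ is smooth and convex, and $F_*\le\tilde F\le F_*+\theta^2$ on the unit ball about $z$, where $0<\theta\le1$. Bounding the directional derivatives of $\tilde F$ from above by difference quotients of step $\theta$ gives
\[
|D\tilde F(z)-DF_*(z)|\le\theta\Big(1+\max_{|\hat z-z|\le1}|D^2F_*(\hat z)|\Big).
\]
Hence we can fix $\eta_0$ so that the integrand $\tilde F$ of Lemma \ref{integrand} and Proposition \ref{barrier} satisfies \eqref{close} with $\eta/2$ in place of $\eta$.

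The inequalities \eqref{b2} are strict on the compact set $K_k$, and they involve $D^2\tilde F$ only on $T_k$. The sets $T_k$ are bounded and form a locally finite family. Theorem \ref{whitney}, with a sufficiently small $\nu$, thus provides a real analytic $F$ that is regular, satisfies \eqref{close}, and satisfies \eqref{b2} in place of $\tilde F$ for all $k$.

\textbf{Step 2.} We prove (i) and (ii). Set $u^\pm=0$ on the axis $\{\bar x=0\}$. By \eqref{b1} and Corollary \ref{vcor}, the functions $u^\pm$ are continuous on $\bar\Omega$, and
\begin{equation}\label{inf}
\lim_{s\to0}u^\pm(se_1+ye_n)/s=+\infty\quad\text{for }|y|<1/2.
\end{equation}
Let $g_j=v$ for $|\bar x|\ge\eps_j$ and $g_j=t_jx_1$ for $|\bar x|\le\eps_j$. These functions are smooth, and $\omega_j=\sup|g_j-v|\to0$ by \eqref{e3}. Let $u_j$ be the solution from Theorem \ref{dirichlet} with boundary values $g_j$.

At an interior maximum of $u^--u_j$ off the axis, we would have $\nabla u^-=\nabla u_j$ and $\nabla^2u^-\le\nabla^2u_j$. This gives $\Lop_Fu^-\le0$, contrary to \eqref{b2}. An interior maximum on the axis is excluded by \eqref{inf}, since $u_j$ is differentiable. So the maximum is attained on $\partial\Omega$, where $u^-\le v\le u_j+\omega_j$. The same argument applies to the minimum of $u^+-u_j$. Therefore
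\[
u^--\omega_j\le u_j\le u^++\omega_j\quad\text{on }\bar\Omega.
\]
The maximum principle gives $|u_i-u_j|\le\omega_i+\omega_j$. Thus $u_j$ converges uniformly to a function $u$ with $u^-\le u\le u^+$. Now (i) follows from \eqref{inf}. If a subsequence of $\nabla u_j$ were bounded on $B_r$, then $u$ would be Lipschitz there, contrary to (i). This proves (ii).

\textbf{Step 3.} We prove (iii). The integrand $F$ is superlinear, and after adding a constant we may assume $F\ge0$. By minimality and \eqref{e3},
\[
\int_\Omega F(\nabla u_j)\,dx\le\int_\Omega F(\nabla g_j)\,dx\le C.
\]
Hence $u_j\rightharpoonup u$ in $W^{1,1}(\Omega)$, and $u$ has finite energy.

Let $w\in u+W_0^{1,1}(\Omega)$ and $\theta>0$, and take $j$ so large that $|u_j-u|\le\theta$. The function $\max\{w-\theta,\min\{u_j,w+\theta\}\}$ has the same trace as $u_j$. Its gradient is $\nabla w$ on $E_j=\{|u_j-w|>\theta\}$ and $\nabla u_j$ elsewhere. Minimality of $u_j$ gives
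\[
\int_{E_j}F(\nabla u_j)\,dx\le\int_{E_j}F(\nabla w)\,dx.
\]
Since $\{|u-w|>2\theta\}\subset E_j\subset\{u\ne w\}$, lower semicontinuity yields
\[
\int_{\{|u-w|>2\theta\}}F(\nabla u)\,dx\le\int_{\{u\ne w\}}F(\nabla w)\,dx.
\]
Let $\theta\to0$, and recall that $\nabla u=\nabla w$ almost everywhere on $\{u=w\}$. We conclude that $u$ is a minimizer. It is unique because $F$ is strictly convex.
\end{proof}

Taking $F_*=(1+|z|^2)^{p/2}$ or $F_*=|z|^2/2$ answers the question in the introduction.

\begin{corollary}\label{standard}
For all $n\ge4$ and $p>1$, there is a real analytic integrand with $D^2F>0$ and standard growth \eqref{growth} that has a continuous minimizer in $W^{1,p}(\Omega)$ which is not locally Lipschitz. For $p=2$, one may require that $F(z)-|z|^2/2$ and $DF(z)-z$ be smaller in modulus than any given positive continuous function.
\end{corollary}

When a source term is allowed, the variable $x_n$ is not needed, and the singularity is a single interior point.

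\begin{theorem}\label{source}
Let $n\ge3$, let $F_*$ be regular on $\R^n$, and let $\eta>0$ be continuous. There are a regular, real analytic $F$ satisfying \eqref{close}, a function $f\in C_c(B_1)$, and a distributional solution $v\in C(\bar B_1)\cap W^{1,1}(B_1)$ of
\[
\nabla\cdot\big(DF(\nabla v)\big)=f\quad\text{in }B_1,
\]
such that $v$ is linear near $\partial B_1$, is smooth off the origin, and has $|\nabla v(x)|\to\infty$ as $x\to0$.
\end{theorem}

\begin{proof}
Carry out Step 1 of the preceding proof in dimension $n+1$ for the integrand $F_*(z)+z_{n+1}^2$. Let $F$ be the restriction of the resulting integrand to $\{z_{n+1}=0\}$, and let $v$ be the function in Corollary \ref{vcor}. Put $f=\Lop_Fv$ off the origin and $f(0)=0$. By \eqref{b2}, $|f|<2\eps_k$ on $A_k$, so $f$ is continuous. It vanishes outside $B_{\eps_1}$, where $v=t_1x_1$. Also, $\partial_1v\ge t_k-1$ on $A_k$.

The smooth functions $g_j$ satisfy $\Lop_Fg_j=f$ outside $B_{\eps_j}$ and $\Lop_Fg_j=0$ inside. By \eqref{e3}, we have $g_j\to v$ in $W^{1,1}(B_1)$ and $DF(\nabla g_j)\to DF(\nabla v)$ in $L^1(B_1)$. The equation follows in the limit.
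\end{proof}

\begin{remark}
{\rm(a)} Second derivatives cannot be included in \eqref{close}, since a small $C^2$ perturbation of $|z|^2/2$ is uniformly elliptic. Corollary \ref{standard} shows that, even for scalar problems, the convergence of $D^2F$ in \cite{CE} cannot be replaced by any rate of convergence of $F$ and $DF$. It also shows that the uniform convexity in \cite{FFM} cannot be weakened to $D^2F>0$.

{\rm(b)} If $DF(z)-z$ is bounded, then $\Delta u$ is the divergence of a bounded field, so $\nabla u$ is locally in $BMO$. By Corollary \ref{standard}, this cannot be improved to $L^\infty$.

{\rm(c)} The construction uses $d\ge2$ in Lemma \ref{saddle}. It does not decide the question for the homogeneous equation \eqref{eq} when $n\le3$.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Aza} D. Azagra, Global and fine approximation of convex functions, \emph{Proc. Lond. Math. Soc.} 107 (2013).

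\bibitem{BS} P. Bella and M. Sch\"affner, Lipschitz bounds for integral functionals with $(p,q)$-growth conditions, arXiv:2202.12999.

\bibitem{BBLV} P. Bousquet, L. Brasco, C. Leone and A. Verde, On the Lipschitz character of orthotropic $p$-harmonic functions, arXiv:1708.09739.

\bibitem{CE} M. Chipot and L. C. Evans, Linearisation at infinity and Lipschitz estimates for certain problems in the calculus of variations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 102 (1986).

\bibitem{DF} C. De Filippis, Necessity of Ladyzhenskaya \& Ural'tseva's sufficient conditions in nonuniform ellipticity, arXiv:2608.30898.

\bibitem{DG} E. De Giorgi, Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari, \emph{Mem. Accad. Sci. Torino} 3 (1957).

\bibitem{DK} G. Dolzmann and J. Kristensen, Higher integrability of minimizing Young measures, \emph{Calc. Var. Partial Differential Equations} 22 (2005).

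\bibitem{DKZ} G. Dolzmann, J. Kristensen and K. Zhang, BMO and uniform estimates for multi-well problems, \emph{Manuscripta Math.} 140 (2013).

\bibitem{FFM} I. Fonseca, N. Fusco and P. Marcellini, An existence result for a nonconvex variational problem via regularity, \emph{ESAIM Control Optim. Calc. Var.} 7 (2002).

\bibitem{Gia} M. Giaquinta, Growth conditions and regularity, a counterexample, \emph{Manuscripta Math.} 59 (1987).

\bibitem{GG} M. Giaquinta and E. Giusti, On the regularity of the minima of variational integrals, \emph{Acta Math.} 148 (1982).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{HS} J. Hirsch and M. Sch\"affner, Growth conditions and regularity, an optimal local boundedness result, arXiv:1911.12822.

\bibitem{HK} L. Hoang and T. Kieu, Global estimates for generalized Forchheimer flows of slightly compressible fluids, arXiv preprint, February 2015.

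\bibitem{Mar} P. Marcellini, Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions, \emph{J. Differential Equations} 90 (1991).

\bibitem{MM} G. Marino and S. Mosconi, Lipschitz regularity for solutions of a general class of elliptic equations, arXiv:2304.00657.

\bibitem{Moo} C. Mooney, Minimizers of convex functionals with small degeneracy set, \emph{Calc. Var. Partial Differential Equations} 59 (2020).

\bibitem{Nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958).

\bibitem{Pog} A. V. Pogorelov, \emph{The Minkowski Multidimensional Problem}, Winston, 1978.

\bibitem{SS} C. Scheven and T. Schmidt, Asymptotically regular problems I: higher integrability, \emph{J. Differential Equations} 248 (2010).

\bibitem{SY} V. \v Sver\'ak and X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, \emph{Proc. Natl. Acad. Sci. USA} 99 (2002).

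\bibitem{Whi} H. Whitney, Analytic extensions of differentiable functions defined in closed sets, \emph{Trans. Amer. Math. Soc.} 36 (1934).

\end{thebibliography}
\end{document}
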